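\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The $t^{1/3}$ process around the shock of ASEP]{The $t^{1/3}$ fluctuation process around the shock of ASEP with random or deterministic initial condition}
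\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymmetric simple exclusion process (ASEP) carries a shock when the initial density is lower on the left than on the right. For the totally asymmetric process with Bernoulli initial condition, Zhang found the one-point law of the $t^{1/3}$ fluctuations that remain after the Gaussian part is subtracted. We obtain the full limit process, for every asymmetry and for a class of initial conditions that contains the Bernoulli and the periodic ones. The height function and the second class particle converge jointly, as processes, at several macroscopic times, and with all moments. The proof rests on a Hopf--Lax formula for ASEP with polylogarithmic error, from which we deduce that distinct characteristic lines carry independent Airy sheets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
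\subsection{Model and previous results}
This paper concerns the fluctuations of the asymmetric simple exclusion process (ASEP) on $\Z$ near a shock. Fix $q\in[0,1)$. A particle jumps one step to the right at rate $1/(1-q)$ and one step to the left at rate $q/(1-q)$, provided the target site is empty. The case $q=0$ is TASEP. We write $\eta_t(x)\in\{0,1\}$ for the occupation variables. The height function is determined by
\[
h(t,x)-h(t,x-1)=1-2\eta_t(x),
\]
with $h(t,0)$ equal to twice the net number of jumps from $0$ to $1$ up to time $t$. Functions of integer variables are extended to real arguments by linear interpolation in each variable.

The initial condition $\eta_0$ is always independent of the dynamics. We give it density $\rho_-$ on the left of the origin and $\rho_+$ on the right, where $0<\rho_-<\rho_+<1$. The corresponding solution of Burgers' equation has a shock of speed $v=1-\rho_--\rho_+$. We take $\eta_0(0)=0$. If a particle is added at the origin and both systems are run with the same clocks, they differ at exactly one site $X_t$. This is the second class particle, and it marks the shock microscopically \cite{FKS91}.

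For the product Bernoulli initial condition, Ferrari and Fontes \cite{FF94} proved that $X_t-vt$ is Gaussian on the scale $t^{1/2}$, and that on this scale it is a function of $\eta_0$. Van Beijeren \cite{vB91} predicted that the fluctuations are of order $t^{1/3}$ once the initial configuration is fixed. For TASEP, Zhang \cite{Zha24} subtracted an explicit function of $\eta_0$ and found the one-point limit law of the remainder on the scale $t^{1/3}$. It is built from two independent Baik--Rains variables, and the derivation uses the Fredholm determinants of \cite{MQR21}.

For TASEP with deterministic initial conditions, products of Tracy--Widom laws at shocks were found in \cite{FN15}; see also \cite{FN20,QR20}. The limit law of the second class particle was obtained in \cite{FGN19}, and its finite-dimensional distributions in a time window of length $t^{2/3}$ in \cite{FN24}. Shocks of the KPZ fixed point are studied in \cite{DS25}.

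Much less is known for $q>0$. Nejjar \cite{Nej20,Nej21} obtained GUE statistics, in an iterated limit, at a special shock where the density jumps from $0$ to $1$. Aggarwal, Corwin and Hegde proved convergence to the Airy sheet \cite{ACH24a} and to the KPZ fixed point \cite{ACH24b} near one characteristic line. A shock, however, is fed by two characteristics with macroscopically different slopes. For densities at distance of order $t^{-1/3}$, decoupling in an iterated limit is shown in \cite{ACH24a}. For macroscopically different densities it is shown in \cite{FG25}, but only for TASEP, because the backwards paths used there are not available for ASEP.

\subsection{New results and methods}
We extend the theorem of \cite{Zha24} to all $q\in[0,1)$ and to every initial condition whose density fluctuations are at most diffusive. We also replace one-point convergence by functional convergence, jointly at several macroscopic times and jointly with the Gaussian part, and we prove convergence of moments. To our knowledge, for $q>0$ no $t^{1/3}$ limit law was known at a shock between two fixed densities in $(0,1)$. For the Bernoulli initial condition, the functional, multi-time and moment statements appear to be new also for $q=0$.

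The proof contains no asymptotic analysis of exact formulas. It uses two known results about the step initial condition: a one-point tail bound \cite{ACG23} and convergence to the Airy sheet \cite{ACH24a}. The main step is to show that Sepp\"al\"ainen's variational formula for TASEP \cite{Sep99} holds for ASEP up to a polylogarithmic error, for every initial condition. In \cite{ACH24b} such a formula is obtained in the scaling limit. The much smaller error here allows us to use the formula $t^{1/4}$ times in a row, and so to treat ASEP as a last passage model.

Several ideas are borrowed. Comparing the order of second class particles with a blocking measure goes back to \cite{FKS91}, and related comparisons appear in \cite{BS10,QS23,ACH24b}. Splitting the initial condition into two halves and proving independence by localization is the strategy of \cite{FN15,FN24} for TASEP. Slow decorrelation is from \cite{CFP12}, and the reduction to a variational problem on a compact interval is in the spirit of \cite{CLW16}. Cutting time into short slabs is also the basis of the gluing construction in \cite{ACS26}.

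\subsection{Main results}
We use the constants
\[
\delta=\rho_+-\rho_-,\quad \alpha_\pm=1-2\rho_\pm=v\mp\delta,\quad \chi_\pm=\rho_\pm(1-\rho_\pm),\quad \lambda_\pm=\pm\tfrac12\delta\chi_\pm^{-1/3},
\]
and $\overline h=v+2\rho_-\rho_+$. The fluctuation of the initial height is
\[
W(y)=h(0,y)-\alpha_\pm y\qquad\text{for }\pm y\ge0 .
\]
The position and the height of the shock, as predicted from the initial condition, are
\begin{equation}\label{eq:xi}
\xi_t=vt+\frac{W(\delta t)-W(-\delta t)}{2\delta},\qquad
\zeta_t=\overline ht+\frac{\alpha_-W(\delta t)-\alpha_+W(-\delta t)}{2\delta}.
\end{equation}
Up to bounded terms these are the centerings of \cite{Zha24}, where $N_r=-W(\delta t)/2$ and $N_l=W(-\delta t)/2$. They are characterized by the two identities
\begin{equation}\label{eq:lines}
\zeta_t+\alpha_\pm(x-\xi_t)=\alpha_\pm x+2\chi_\pm t+W(\pm\delta t).
\end{equation}
By the \emph{Bernoulli initial condition} we mean that the $\eta_0(x)$ are independent, with mean $\rho_\pm$ for $\pm x>0$. The result to be improved is the following.

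\begin{theorem}[\cite{Zha24}]\label{thm:old}
Let $q=0$ and take the Bernoulli initial condition. Then $T^{-1/3}(h(T,\xi_T)-\zeta_T)$ converges in law to the minimum of two independent rescaled Baik--Rains variables, and $T^{-1/3}(X_T-\xi_T)$ converges in law to the difference of two such variables.
\end{theorem}

For $u,z\in\R$ put $t=T+uT^{2/3}$ and
\[
\sX_T(u)=\frac{X_t-\xi_t}{T^{1/3}},\qquad \sh_T(u,z)=\frac{h(t,\xi_t+zT^{1/3})-\zeta_t}{T^{1/3}}.
\]
To describe the limit, let $\cS^-,\cS^+$ be Airy sheets \cite{DOV22}. They are normalized so that $\cS^\pm(w,u)+(w-u)^2$ has the Tracy--Widom law $F_{\rm GUE}$. Given functions $f^-,f^+$, set
\begin{equation}\label{eq:Z}
\fh^\pm(u)=\sup_{w\in\R}\{f^\pm(w)+\cS^\pm(w,u)\},\qquad
Z^\pm(u)=\chi_\pm^{2/3}\big(\fh^\pm(\lambda_\pm u)-f^\pm(\lambda_\pm u)\big),
\end{equation}
\begin{equation}\label{eq:limit}
\sX(u)=\frac{Z^-(u)-Z^+(u)}{\delta},\qquad
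\sh(u,z)=\min\{\alpha_-z-2Z^-(u),\ \alpha_+z-2Z^+(u)\}.
\end{equation}
The process $\fh^\pm$ is the KPZ fixed point at time one started from $f^\pm$ \cite{MQR21,NQR20}. Two cases are classical; see also \cite{CFS18}.
\begin{itemize}[leftmargin=2em]
\item If $f^\pm$ is an independent two-sided Brownian motion of variance $2$, then $\fh^\pm$ is the $\mathrm{Airy}_{\rm stat}$ process \cite{BFP10}. The variable $\fh^\pm(0)$ has the Baik--Rains law $F_0$ \cite{BR00}, which has mean zero.
\item If $f^\pm=0$, then $\fh^\pm(u)=2^{1/3}\mathcal A_1(2^{-2/3}u)$ for an $\mathrm{Airy}_1$ process $\mathcal A_1$, and $\PP(\fh^\pm(0)\le s)=F_{\rm GOE}(2^{2/3}s)$.
\end{itemize}
Convergence in law of processes is always locally uniform. For processes with jumps this means that, uniformly on compact sets, they are within $o(1)$ in probability of continuous processes that converge weakly.

\begin{theorem}\label{thm:bernoulli}
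Let $q\in[0,1)$, take the Bernoulli initial condition, and let $0<\tau_1<\dots<\tau_m$. As $T\to\infty$, the pairs $(\sX_{\tau_jT},\sh_{\tau_jT})$, $1\le j\le m$, converge jointly in law to $m$ independent copies of $(\sX,\sh)$. Here $f^-,f^+,\cS^-,\cS^+$ are independent and $f^\pm$ are two-sided Brownian motions of variance $2$.

The convergence is joint with that of $T^{-1/2}W(T\,\cdot)$ to its Gaussian limit, and the copies are independent of this limit. All joint moments of the values of $\sX_{\tau_jT}$ and $\sh_{\tau_jT}$ converge.
\end{theorem}

\begin{corollary}\label{cor:bernoulli}
Let $q\in[0,1)$ and take the Bernoulli initial condition. Then
\begin{align}
\lim_{T\to\infty}\PP\big(h(T,\xi_T)-\zeta_T\ge-2sT^{1/3}\big)&=F_0(\chi_-^{-2/3}s)\,F_0(\chi_+^{-2/3}s),\label{eq:product}\\
\lim_{T\to\infty}T^{-2/3}\,\E(X_T-\xi_T)^2&=\frac{\chi_-^{4/3}+\chi_+^{4/3}}{\delta^2}\int s^2\,dF_0(s),\label{eq:var}\\
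\lim_{T\to\infty}T^{-2/3}\,\E\Var(X_T\mid\eta_0)&=\frac{\chi_-^{4/3}+\chi_+^{4/3}}{\delta^2}\;c_*,\label{eq:quenched}
\end{align}
where $c_*=\E\Var(\fh^+(0)\mid f^+)\in(0,\infty)$ does not depend on $q$ or $\rho_\pm$.
\end{corollary}

The limit \eqref{eq:quenched} confirms the exponent predicted in \cite{vB91}. It also shows that no function of $\eta_0$ approximates $X_T$ to within $o(T^{1/3})$ in $L^2$.

\begin{remark}
In \cite{Zha24} the arguments of $F_0$ carry additional factors $1-2\rho_\pm$. These should be omitted, since with them the limit is not a distribution function when $\rho_+\ge1/2$. Our scale for the second class particle also differs from the one printed there by a factor $2$; it agrees with \cite{FN24}.

In \cite{Zha24} the centering at time $T+uT^{2/3}$ uses $W(\pm\delta T)$ instead of $W(\pm\delta t)$. With that choice the proof below goes through unchanged, and the term $f^\pm(\lambda_\pm u)$ disappears from \eqref{eq:Z}. The limit is then built from two independent $\mathrm{Airy}_{\rm stat}$ processes.
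\end{remark}

Theorem \ref{thm:bernoulli} is a special case of a result for general initial conditions. Write $\|\cdot\|_n$ for the $L^n(\PP)$ norm. Our assumption is that for every $n\ge1$ there is $C_n$ with
\begin{equation}\label{eq:A}
\|W(x)-W(y)\|_n\le C_n|x-y|^{1/2}\qquad\text{for all }x,y\in\R.
\end{equation}
The two characteristics that reach the shock at time $T$ start from $\pm\delta T$. We rescale the initial condition around these points:
\[
f_T^\pm(w)=-\frac{W(\pm\delta T+2\chi_\pm^{1/3}T^{2/3}w)-W(\pm\delta T)}{2\chi_\pm^{2/3}T^{1/3}}.
\]

\begin{theorem}\label{thm:general}
Let $q\in[0,1)$ and assume \eqref{eq:A}.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item Let $0<\tau_1<\dots<\tau_m$, and let $Y_T$ be a function of $\eta_0$ with values in a Polish space. Suppose that $(Y_T,(f^\pm_{\tau_jT})_{j,\pm})$ converges in law to $(Y,(f_j^\pm)_{j,\pm})$. Then, jointly with this convergence, $(\sX_{\tau_jT},\sh_{\tau_jT})_{j\le m}$ converges in law to $(\sX_j,\sh_j)_{j\le m}$. The pair $(\sX_j,\sh_j)$ is built from $f_j^\pm$ and $\cS_j^\pm$ by \eqref{eq:Z} and \eqref{eq:limit}. The $2m$ Airy sheets $\cS_j^\pm$ are independent of each other and of $(Y,(f_j^\pm)_{j,\pm})$.
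\item For every $n$ there is $C_n'$ such that, for all $T\ge1$,
\[
\|X_T-\xi_T\|_n+\|h(T,\xi_T)-\zeta_T\|_n\le C_n'T^{1/3}.
\]
\end{enumerate}
\end{theorem}

The two halves of the initial condition need not be independent. The next corollary extends to ASEP the GOE and $\mathrm{Airy}_1$ limits proved for TASEP in \cite{FN15,FGN19,FN24}.

\begin{corollary}\label{cor:flat}
Let $q\in[0,1)$ and let $W$ be deterministic and bounded, as it is when $\eta_0$ is periodic on each half-line. Then
\[
\frac{X_{T+uT^{2/3}}-v(T+uT^{2/3})}{T^{1/3}}\ \longrightarrow\
\frac{2^{1/3}}{\delta}\Big(\chi_-^{2/3}\mathcal A_1(2^{-2/3}\lambda_-u)-\chi_+^{2/3}\mathcal A_1'(2^{-2/3}\lambda_+u)\Big)
\]
in law as a process in $u$, and with all moments. Here $\mathcal A_1,\mathcal A_1'$ are independent $\mathrm{Airy}_1$ processes. Moreover,
\[
\lim_{T\to\infty}\PP\big(h(T,vT)-\overline hT\ge-2sT^{1/3}\big)=F_{\rm GOE}\big((2/\chi_-)^{2/3}s\big)\,F_{\rm GOE}\big((2/\chi_+)^{2/3}s\big).
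\]
\end{corollary}

We now state the two results behind these theorems. A \emph{height profile} is a function $g:\Z\to\Z$ with increments $\pm1$. Let $\Phi_{s,t}g$ be its evolution from time $s$ to time $t$, where all profiles use the same clocks. The evolution of a step is
\[
H(s,y;t,x)=\big(\Phi_{s,t}|\cdot-y|\big)(x).
\]

\begin{theorem}\label{thm:hopflax}
There are $M,C,c>0$, depending only on $q$, with the following property. For every height profile $g$, every $x\in\Z$ and every $t\ge2$, the error
\[
\mathcal E=\min_{y\in\Z,\ |y-x|\le Mt}\{g(y)+H(0,y;t,x)\}-\Phi_{0,t}g(x)
\]
is nonnegative and satisfies $\PP(\mathcal E>k\log t)\le Cte^{-ck^2}+2e^{-t}$ for all $k\ge1$.
\end{theorem}

For $\alpha\in(-1,1)$ and $\chi=(1-\alpha^2)/4$, define the tilted kernel
\[
K_\alpha(s,y;t,x)=H(s,y;t,x)-\alpha(x-y)-2\chi(t-s).
\]
Its rescaling around the line $s\mapsto a+\alpha s$ is
\[
\cS_t^{a,\alpha}(w,u)=-\frac{K_\alpha\big(0,\,a+2\chi^{1/3}t^{2/3}w;\ t,\,a+\alpha t+2\chi^{1/3}t^{2/3}u\big)}{2\chi^{2/3}t^{1/3}}.
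\]

\begin{theorem}\label{thm:indep}
Let $(a_i,\alpha_i)\in\R\times(-1,1)$, $1\le i\le m$, be distinct pairs. Let $t_i=t_i(T)$ be such that $t_i/T$ has a limit in $(0,\infty)$. As $T\to\infty$, the processes $\cS_{t_i}^{a_iT,\alpha_i}$ converge jointly in law to $m$ independent Airy sheets.
\end{theorem}

The lines may cross or share an endpoint. As a further application we treat the collision of any number of rarefaction fans.

\begin{corollary}\label{cor:fans}
Let $-1<a_1<\dots<a_m<1$ and $\chi_i=(1-a_i^2)/4$. Let $y_i=a_iT+O(1)$ and $e_i=-a_i^2T/2+O(1)$ be even integers, and let $g_T(x)=\min_i\{e_i+|x-y_i|\}$. Then, for every $q\in[0,1)$,
\[
\lim_{T\to\infty}\PP\big(\Phi_{0,T}g_T(0)\ge T/2-2sT^{1/3}\big)=\prod_{i=1}^mF_{\rm GUE}(\chi_i^{-2/3}s).
\]
\end{corollary}

\subsection{Outline}
Section \ref{sec:height} proves Theorem \ref{thm:hopflax} and records the estimates for the step initial condition. Section \ref{sec:indep} proves Theorem \ref{thm:indep} and Corollary \ref{cor:fans}. In Section \ref{sec:conv} we split the initial condition into a left and a right half and find the limit of each. Section \ref{sec:second} puts the halves together, locates the second class particle and proves the remaining results. The appendix proves a uniform lower bound on the kernel $K_\alpha$.

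\section{ASEP height function}\label{sec:height}

\subsection{Graphical construction}
Each $x\in\Z$ carries a Poisson clock of rate $\kappa=(1+q)/(1-q)$, which acts on the edge $(x,x+1)$. Each ring is independently marked \emph{right} with probability $1/(1+q)$, and \emph{left} otherwise. A ring moves a particle across the edge in the direction of the mark, if this is possible. In terms of the height profile, a ring at $x$ replaces $g(x)$ by
\[
\min\{g(x-1),g(x+1)\}+1\ \ \text{(right)},\qquad \max\{g(x-1),g(x+1)\}-1\ \ \text{(left)}.
\]
In a bounded time interval there are almost surely infinitely many clocks on each side of the origin that do not ring. Hence $\Phi_{s,t}$ is well defined. It has three standard properties.
\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
\item $\Phi_{s,t}$ commutes with adding constants and preserves the order $g\le g'$.
\item If $g-g'$ is nondecreasing, then so is $\Phi_{s,t}g-\Phi_{s,t}g'$. This is the preservation of the order $\eta\le\eta'$.
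\item There is $M\ge2$ such that the following holds for $r=t-s\ge2$ and $x\in\Z$, outside an event of probability $2e^{-r}$. For every $g$, the value $\Phi_{s,t}g(x)$ does not change if we modify $g$, or delete rings, outside $[x-Mr,x+Mr]$.
\end{enumerate}
For (P3), follow backwards in time the interval on which the value can depend. Each endpoint moves outwards by one step at the rings of its current site, so it makes a Poisson number of steps with mean $\kappa r$.

Since $g\le g(y)+|\cdot-y|$, property (P1) gives, for all $y$,
\begin{equation}\label{eq:upper}
\Phi_{s,t}g(x)\le g(y)+H(s,y;t,x).
\end{equation}
In particular, for $s<s'<t$ and all $z$,
\begin{equation}\label{eq:triangle}
K_\alpha(s,y;t,x)\le K_\alpha(s,y;s',z)+K_\alpha(s',z;t,x).
\end{equation}
By (P2),
\begin{equation}\label{eq:quad}
x\mapsto K_\alpha(s,y';t,x)-K_\alpha(s,y;t,x)\ \text{ is nonincreasing when }y<y'.
\end{equation}
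The function $H$ is $1$-Lipschitz in $x$, and by (P1) also in $y$. It equals $|x-y|$ at every site $x$ whose clock has not rung, and such sites exist arbitrarily far out on both sides. Therefore, if $N_x$ is the number of rings at $x$ during $(s,t]$,
\begin{equation}\label{eq:crude}
|x-y|\le H(s,y;t,x)\le|x-y|+2N_x .
\end{equation}

\subsection{The variational formula}
TASEP commutes with taking the minimum of two profiles. ASEP does not, but for ordered configurations the defect is of order one, uniformly in time.

\begin{lemma}\label{lem:glue}
Let $g^-,g^+$ be height profiles such that $g^--g^+$ is nondecreasing and vanishes at some $a\in\Z$. Let $g=\min\{g^-,g^+\}$, and write $g_t,g_t^\pm$ for the images under $\Phi_{0,t}$. For each $t$ there is an integer random variable $I\ge0$ such that, for all $x\in\Z$,
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item $0\le\min\{g_t^-(x),g_t^+(x)\}-g_t(x)\le2\sqrt I$;
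\item $g_t(x)=\min\{g_t^-(x),g_t^+(x)\}$ if $|g_t^-(x)-g_t^+(x)|\ge2I$.
\end{enumerate}
Moreover $\PP(I\ge k)\le Ce^{-ck}$, where $C,c>0$ depend only on $q$.
\end{lemma}

\begin{proof}
By (P2), the three configurations satisfy $\eta^-_s\le\eta_s\le\eta^+_s$ at all times. Call $x$ a \emph{discrepancy} if $\eta_s^-(x)=0$ and $\eta_s^+(x)=1$, and call $\eta_s(x)$ its \emph{letter}. Initially the discrepancies at sites $x\le a$ have letter $0$, and the others have letter $1$. Let $I$ be the number of pairs of discrepancies $x<x'$ at time $t$ such that $x$ has letter $1$ and $x'$ has letter $0$.

At time $t$, let $n_1(x)$ be the number of letters $1$ at sites $\le x$, and let $n_0(x)$ be the number of letters $0$ at sites $>x$. We have $g_t=g_t^-$ far to the left and $g_t=g_t^+$ far to the right. Summing increments gives
\[
g_t^-(x)-g_t(x)=2n_1(x),\qquad g_t^+(x)-g_t(x)=2n_0(x).
\]
Since $n_0(x)n_1(x)\le I$, the smaller of the two numbers is at most $\sqrt I$. This is (i). If both are positive, then $|n_1(x)-n_0(x)|<n_0(x)n_1(x)\le I$. This gives (ii).

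To bound $I$, condition on all ring times, and choose $a_1<a<a_2$ whose clocks do not ring in $[0,t]$. At all times up to $t$, the letters at sites $\le a_1$ are $0$ and those at sites $>a_2$ are $1$. The letters in $(a_1,a_2]$, read from left to right, form a finite word $\omega_s$. It is a rearrangement of $\omega_0=0\cdots01\cdots1$, and $I$ is its number of inversions $\operatorname{inv}(\omega_t)$.

A ring can change the word only if both ends of its edge are discrepancies. Such a ring does not affect $\eta^\pm$. If the two letters differ, it resets them to $01$ with probability $1/(1+q)$ and to $10$ with probability $q/(1+q)$. This update preserves the measure $\pi(\omega)=q^{\operatorname{inv}(\omega)}$ on rearrangements of $\omega_0$, where $0^0=1$.

Give each of the finitely many rings between $a_1$ and $a_2$ two independent marks. Let it use the second mark if both ends of its edge are discrepancies, and the first mark otherwise. This does not change the law of the process. The evolution of $\eta^\pm$ is determined by the first marks, so we condition on those too. Then $\omega_t$ is obtained from $\omega_0$ by a deterministic sequence of independent updates, each of which preserves $\pi$. The point mass at $\omega_0$ is bounded by $\pi$, hence so is the conditional law of $\omega_t$.

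A rearrangement with $j$ inversions is determined by the partition of $j$ that lists the number of letters $0$ to the right of each letter $1$. There are at most $e^{C\sqrt j}$ partitions of $j$. Hence $\PP(I\ge k)\le\sum_{j\ge k}e^{C\sqrt j}q^j\le C'e^{-ck}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopflax}]
The error is nonnegative by \eqref{eq:upper}. For an interval $U$ with integer endpoints, let $g^U$ be the profile that equals $g$ on $U$, has slope $-1$ to the left of $U$, and has slope $+1$ to the right of $U$.

Split $U$ at an interior integer $a$ into a left part $U'$ and a right part $U''$, both containing $a$. Then $g^{U''}$ has slope $-1$ to the left of $a$, and $g^{U'}$ has slope $+1$ to the right of $a$. So $g^{U'}-g^{U''}$ is nondecreasing and vanishes at $a$, and $g^U=\min\{g^{U'},g^{U''}\}$. Lemma \ref{lem:glue} provides a variable $I_U$ with
\begin{equation}\label{eq:split}
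\Phi_{0,t}g^U(x)\ge\min\{\Phi_{0,t}g^{U'}(x),\Phi_{0,t}g^{U''}(x)\}-2\sqrt{I_U}.
\end{equation}
If $U$ has length one, then $g^U=g(y)+|\cdot-y|$, where $y$ is the endpoint at which $g$ is smaller. In this case $\Phi_{0,t}g^U(x)=g(y)+H(0,y;t,x)$.

Start from $U_0=[x-\lfloor Mt\rfloor,x+\lfloor Mt\rfloor]$ and bisect, rounding midpoints, until all intervals have length one. There are at most $2Mt$ splittings, arranged in at most $C\log t$ generations. Iterating \eqref{eq:split} gives
\[
\Phi_{0,t}g^{U_0}(x)\ge\min_{y\in U_0\cap\Z}\{g(y)+H(0,y;t,x)\}-2C\log t\,\max_U\sqrt{I_U}.
\]
By (P3), the left side equals $\Phi_{0,t}g(x)$ outside an event of probability $2e^{-t}$. A union bound over the variables $I_U$ finishes the proof.
\end{proof}

By conditioning, Theorem \ref{thm:hopflax} applies on any time interval $(s,t]$ with $t-s\ge2$, and to any random profile that is independent of the clocks in that interval.

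\subsection{The step initial condition}
We quote two results. Both sources work with the number of particles to the right of $x$, which is $(H(0,0;t,x)-x)/2$. In \cite{ACH24a} the jump rates are $1$ and $q$, so our time $t$ is their time $t/(1-q)$.

\begin{theorem}[{\cite[Proposition 3.4 and Appendix B]{ACG23}}]\label{thm:acg}
For $q\in[0,1)$ and $\theta>0$ there are $C,c>0$ such that, for all large $t$, all integers $|x|\le(1-\theta)t$ and all $0\le k\le t$,
\[
\PP\Big(\Big|H(0,0;t,x)-\frac{t^2+x^2}{2t}\Big|>kt^{1/3}\Big)\le Ce^{-ck}.
\]
\end{theorem}

By \eqref{eq:crude} and the Poisson tail of $N_x$, the bound extends to all $t\ge2$ and $k\ge0$ after a change of constants.

\begin{theorem}[\cite{ACH24a}]\label{thm:ach}
For $q\in[0,1)$ and $\alpha\in(-1,1)$, the process $\cS_t^{0,\alpha}$ converges in law to the Airy sheet as $t\to\infty$, uniformly on compact subsets of $\R^2$.
\end{theorem}

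We use Theorem \ref{thm:acg} through the next lemma, which is proved in the appendix. Put
\[
\psi_r(d)=\min\{d^2/r,\,|d|\}.
\]
This function is nonincreasing in $r$.

\begin{lemma}\label{lem:kernel}
Fix $\alpha\in(-1,1)$. There are $c_0,c,C>0$ such that the following holds for $r=t-s\ge2$, $x\in\Z$ and $k\ge0$. For $y\in\Z$ write $d=x-y-\alpha r$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item If $|d|\le c_0r$, then $\PP\big(|K_\alpha(s,y;t,x)-\tfrac{d^2}{2r}|>kr^{1/3}\big)\le Ce^{-ck}$.
\item There is a function $\Xi=\Xi(s,t,x)\ge0$ of the clocks, with $\PP(\Xi>k)\le Ce^{-ck}$, such that
\[
K_\alpha(s,y;t,x)\ge c_0\psi_r(d)-\Xi r^{1/3}\qquad\text{for all }y\in\Z .
\]
\end{enumerate}
\end{lemma}

We fix some notation for the rest of the paper. An event is \emph{overwhelming} if its complement has probability $O(T^{-n})$ for every $n$, uniformly in any other parameters. We write $A\prec B$ if $\{A\le T^\eps B\}$ is overwhelming for every $\eps>0$. The symbol $O_\prec(B)$ denotes a term whose absolute value is $\prec B$. By a union bound, such estimates hold simultaneously for polynomially many values of the parameters. On time intervals of length between $T^{1/2}$ and $CT$, Theorem \ref{thm:hopflax} gives $\mathcal E\prec1$. Finally, $o_\PP(1)$ denotes a term that tends to zero in probability.

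\section{Splitting into slabs and asymptotic independence}\label{sec:indep}

We show that the kernels along distinct lines are within $O_\prec(T^{1/4})$ of exactly independent random fields.

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Fix $R>0$. We first consider one line and drop its index $i$. Write $\gamma(s)=aT+\alpha s$ and $K=K_\alpha$. Let $n=\lceil T^{1/4}\rceil$, $\ell=t/n$ and $s_j=j\ell$, so that $\ell$ is of order $T^{3/4}$. Define the windows
\[
J_j=\begin{cases}\{y\in\Z:|y-\gamma(s_j)|\le RT^{2/3}\},&j\in\{0,n\},\\ \{y\in\Z:|y-\gamma(s_j)|\le T^{7/10}\},&0<j<n.\end{cases}
\]
Put $K_j(z,z')=K(s_{j-1},z;s_j,z')$. For $y_0\in J_0$ and $y_n\in J_n$, let
\[
\Pi(y_0,y_n)=\min_{y_1\in J_1,\dots,y_{n-1}\in J_{n-1}}\ \sum_{j=1}^nK_j(y_{j-1},y_j).
\]

\emph{Step 1: reduction to paths in the windows.} We claim that
\begin{equation}\label{eq:path}
0\le\Pi(y_0,y_n)-K(0,y_0;t,y_n)\prec T^{1/4}.
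\end{equation}
The first inequality follows from \eqref{eq:triangle}. For the second, fix $\eps\in(0,1/20)$. On an overwhelming event, the following bounds hold for all $y_0\in J_0$, $y_n\in J_n$, $2\le j\le n$, $z'\in J_j$, and all integers $z$ with $|z-z'|\le M\ell$:
\begin{gather}
\min_{|y-z'|\le M\ell}\{K(0,y_0;s_{j-1},y)+K_j(y,z')\}\le K(0,y_0;s_j,z')+T^\eps,\label{eq:g1}\\
K(0,y_0;t,y_n)\le T^{1/3+\eps},\qquad K(0,y_0;s_{j-1},z)\ge-T^{1/3+\eps},\label{eq:g2}\\
K(s_{j-1},z;t,y_n)\ge c_0\psi_t\big(y_n-z-\alpha(t-s_{j-1})\big)-T^{1/3+\eps}.\label{eq:g3}
\end{gather}
The first is Theorem \ref{thm:hopflax} for the profile $H(0,y_0;s_{j-1},\cdot)$. The others follow from Lemma \ref{lem:kernel}.

On this event we construct a path backwards from $y_n$. Suppose that $j\ge2$ and that $y_j,\dots,y_n$ have been chosen in their windows. Let $y_{j-1}$ be a minimizer in \eqref{eq:g1} for $z'=y_j$. Adding the instances of \eqref{eq:g1} used so far gives
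\begin{equation}\label{eq:sum}
K(0,y_0;s_{j-1},y_{j-1})+\sum_{l=j}^nK_l(y_{l-1},y_l)\le K(0,y_0;t,y_n)+nT^\eps.
\end{equation}
By \eqref{eq:triangle}, the sum over $l$ is at least $K(s_{j-1},y_{j-1};t,y_n)$. So \eqref{eq:g2} and \eqref{eq:g3} imply
\[
c_0\psi_t(d)\le4T^{1/3+\eps},\qquad\text{where } d=\big(y_n-\gamma(t)\big)-\big(y_{j-1}-\gamma(s_{j-1})\big).
\]
Hence $|d|\le CT^{2/3+\eps/2}$. Since $2/3+\eps/2<7/10$, we get $y_{j-1}\in J_{j-1}$ for large $T$, and the construction continues. For $j=2$ the left side of \eqref{eq:sum} is at least $\Pi(y_0,y_n)$. This proves \eqref{eq:path}.

\emph{Step 2: few boxes are shared.} Attach to the $j$th slab the space-time box
\[
Q_j=(s_{j-1},s_j]\times[\gamma(s_j)-2M\ell,\ \gamma(s_j)+2M\ell].
\]
Call a box \emph{shared} if it meets a box of another line. Every point $(s,x)$ in a box of line $i$ satisfies $|x-\gamma_i(s)|\le CT^{3/4}$. So boxes of lines $i\ne i'$ can meet only at times $s$ with
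\[
|(a_i-a_{i'})T+(\alpha_i-\alpha_{i'})s|\le2CT^{3/4}.
\]
If $\alpha_i\neq\alpha_{i'}$, these times form an interval of length $O(T^{3/4})$. If $\alpha_i=\alpha_{i'}$, then $a_i\ne a_{i'}$ and there are no such times for large $T$. The number of shared boxes is therefore bounded uniformly in $T$.

\emph{Step 3: an independent approximation.} For $z\in J_{j-1}$ and $z'\in J_j$ we define $\widehat K_j(z,z')$ as follows.

If $Q_j$ is not shared, it is the value of $K_j(z,z')$ computed after deleting all rings outside $Q_j$. By (P3), and since $T^{7/10}\le M\ell$, it equals $K_j(z,z')$ on an overwhelming event.

If $Q_j$ is shared, we set $\widehat K_j(z,z')=(z'-z-\alpha\ell)^2/(2\ell)$. Here $|z'-z-\alpha\ell|\le2T^{7/10}\le c_0\ell$. So Lemma \ref{lem:kernel}(a) gives $|\widehat K_j-K_j|\prec T^{1/4}$.

Define $\widehat\Pi$ like $\Pi$, with $\widehat K_j$ in place of $K_j$. By Steps 1 and 2,
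\[
\max_{y_0\in J_0,\,y_n\in J_n}|\widehat\Pi(y_0,y_n)-K(0,y_0;t,y_n)|\prec T^{1/4}.
\]
The fields $\widehat\Pi$ of different lines depend on the rings in disjoint deterministic regions, so they are independent. The error vanishes after division by $T^{1/3}$.

Each $\cS_{t_i}^{a_iT,\alpha_i}$ converges to the Airy sheet, by Theorem \ref{thm:ach} and translation invariance; rounding $a_iT$ to an integer changes $K$ by $O(1)$. Since $R$ is arbitrary, the joint limit is the product of these laws.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fans}]
The parity condition makes $g_T$ a height profile. Since $H$ is $1$-Lipschitz in $y$, and by (P1), every $y\in\Z$ satisfies
\[
g_T(y)+H(0,y;T,0)\ge\min_i\{e_i+H(0,y_i;T,0)\}\ge\Phi_{0,T}g_T(0).
\]
By Theorem \ref{thm:hopflax}, the last two expressions differ by $O_\prec(1)$. Also
\[
e_i+H(0,y_i;T,0)=T/2-2\chi_i^{2/3}T^{1/3}\,\cS_T^{a_iT,-a_i}(0,0)+O(1).
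\]
The result now follows from Theorem \ref{thm:indep}.
\end{proof}

\section{\texorpdfstring{Convergence of $h^-$ and $h^+$}{Convergence of the two halves}}\label{sec:conv}

From now on we assume \eqref{eq:A}. As in \cite{FN24}, define
\[
h^\pm(0,y)=\begin{cases}h(0,y),&\pm y\ge0,\\ |y|,&\pm y<0,\end{cases}\qquad h^\pm(t,\cdot)=\Phi_{0,t}h^\pm(0,\cdot).
\]
The two halves are treated in the same way. We fix a sign and drop it from $\alpha,\chi,\lambda$ and $f_T$. Write $K=K_\alpha$, $y_*=\pm\delta T$, $\bar y=\lfloor y_*\rfloor$, and
\[
G(t,x)=h^\pm(t,x)-\alpha x-2\chi t .
\]
Thus $G(0,y)=W(y)$ for $\pm y\ge0$, and $G(0,y)\ge0$ otherwise. By \eqref{eq:lines},
\begin{equation}\label{eq:GW}
h^\pm(t,x)-\zeta_t-\alpha(x-\xi_t)=G(t,x)-W(\pm\delta t).
\end{equation}
For $x\in\Z$ and $T^{1/2}\le t-s\le2T$, inequality \eqref{eq:upper} and Theorem \ref{thm:hopflax} read
\begin{align}
G(t,x)&\le G(s,y)+K(s,y;t,x)\qquad\text{for all }y\in\Z,\label{eq:Gup}\\
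G(t,x)&\ge\min_{|y-x|\le M(t-s)}\{G(s,y)+K(s,y;t,x)\}-O_\prec(1).\label{eq:Glow}
\end{align}

\subsection{Localizing the minimizer}
Let $\Lambda=\{y\in\Z:|y-y_*|\le(M+2)T\}$, and put
\[
\Psi_s(y,x)=G(0,y)-W(y_*)+K(0,y;s,x).
\]

\begin{lemma}\label{lem:parabola}
There is $c_1>0$ such that the following holds for each $R>0$ and all large $T$. Let $s\in[T/2,T]$. Let $x$ be an integer, possibly depending on $\eta_0$, with $|x-y_*-\alpha s|\le RT^{2/3}$. Then there is a random variable $\Upsilon\ge0$, with $\|\Upsilon\|_n\le C_{n,R}$ for all $n$, such that
\begin{equation}\label{eq:parabola}
\Psi_s(\bar y,x)\le\Upsilon T^{1/3},\qquad \Psi_s(y,x)\ge c_1\frac{(y-y_*)^2}{T}-\Upsilon T^{1/3}\quad\text{for all }y\in\Lambda.
\end{equation}
Moreover,
\begin{equation}\label{eq:Gmin}
G(s,x)-W(y_*)=\min_{y\in\Lambda}\Psi_s(y,x)+O_\prec(1).
\end{equation}
In particular $|G(s,x)-W(y_*)|\le\Upsilon T^{1/3}+O_\prec(1)$.
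\end{lemma}

\begin{proof}
For $n>2$ and $L>0$, assumption \eqref{eq:A} and dyadic chaining give
\[
\Big\|\sup_{|y-y_*|\le L}|W(y)-W(y_*)|\Big\|_n\le\sum_{i\ge0}2^{(i+1)/n}C_n(2^{-i}L)^{1/2}\le C_n''L^{1/2}.
\]
Write $\nu=|y-y_*|T^{-2/3}$. Apply this bound with $L=2^jT^{2/3}$ for $j\ge0$, and use $\sum_j2^{-j/2}<\infty$. It follows that every moment of
\[
\Theta=\sup_{y\in\R}\frac{|W(y)-W(y_*)|}{T^{1/3}(1+\nu)}
\]
is bounded uniformly in $T$. For all $y$ we have
\begin{equation}\label{eq:theta}
G(0,y)-W(y_*)\ge-\Theta T^{1/3}(1+\nu).
\end{equation}
For $\pm y\ge0$ this is the definition of $\Theta$. For the other $y$ it holds because $G(0,y)\ge0=W(0)$ and $|y-y_*|\ge|y_*|$.

Now let $y\in\Lambda$ and $d=x-y-\alpha s$. Then $|d|\le(M+3)T$, and therefore $\psi_s(d)\ge d^2/((M+3)T)$. Also $d^2\ge\frac12(y-y_*)^2-R^2T^{4/3}$. Lemma \ref{lem:kernel}(b), applied conditionally on $\eta_0$, gives
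\[
K(0,y;s,x)\ge T^{1/3}\big(2c_1\nu^2-4c_1R^2-\Xi\big),\qquad c_1=\frac{c_0}{4(M+3)}.
\]
Add \eqref{eq:theta} and use $\Theta\nu\le c_1\nu^2+\Theta^2/(4c_1)$. Since $|G(0,\bar y)-W(y_*)|\le2$, both bounds in \eqref{eq:parabola} hold with
\[
\Upsilon=2+4c_1R^2+\Xi+\Theta+\frac{\Theta^2}{4c_1}+T^{-1/3}|K(0,\bar y;s,x)|.
\]
The last term has bounded moments by Lemma \ref{lem:kernel}(a). Finally, $\Lambda$ contains every integer $y$ with $|y-x|\le Ms$. So \eqref{eq:Gmin} follows from \eqref{eq:Gup} and \eqref{eq:Glow}, again conditionally on $\eta_0$.
\end{proof}

\subsection{Identifying the limit}
We first look at a time slightly before the observation window. For the rest of this section put
\[
s=T-T^{3/4},\qquad b=2\chi^{1/3}T^{2/3},\qquad \sigma=2\chi^{2/3}T^{1/3},\qquad x(u)=y_*+\alpha s+bu,
\]
\[
\sG_T(u)=-\frac{G(s,x(u))-W(y_*)}{\sigma},\qquad \sS_T(w,u)=-\frac{K(0,y_*+bw;s,x(u))}{\sigma}.
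\]

\begin{proposition}\label{prop:trunc}
For all $R,\eps>0$,
\[
\lim_{L\to\infty}\limsup_{T\to\infty}\PP\Big(\sup_{|u|\le R}\Big|\sG_T(u)-\max_{|w|\le L}\{f_T(w)+\sS_T(w,u)\}\Big|>\eps\Big)=0.
\]
\end{proposition}

\begin{proof}
Let $x_1=\lfloor x(-R)\rfloor$ and $x_2=\lceil x(R)\rceil$. Apply \eqref{eq:parabola} at these two points. By Markov's inequality, with probability at least $1-C_RL^{-2}$,
\[
\Psi_s(y,x_i)>\Psi_s(\bar y,x_i)\qquad\text{for }i=1,2\text{ and all }y\in\Lambda\text{ with }|y-y_*|>bL.
\]
By \eqref{eq:quad}, the difference $\Psi_s(y,x)-\Psi_s(\bar y,x)$ is monotone in $x$. It is therefore positive for all $x\in[x_1,x_2]$ and the same $y$.

So, for every integer $x\in[x_1,x_2]$, the minimum in \eqref{eq:Gmin} may be restricted to $|y-y_*|\le bL$. For large $T$ we have $G(0,y)=W(y)$ in this range, and so
\[
\Psi_s(y_*+bw,x(u))=-\sigma\big(f_T(w)+\sS_T(w,u)\big).
\]
Passing from integer to real $x$ and $y$ costs $O(1)$, because all functions involved are Lipschitz.
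\end{proof}

We restore the signs in the next statement.

\begin{proposition}\label{prop:joint}
Under the hypotheses of Theorem \ref{thm:general}(a), the family $(Y_T,(f^\pm_{\tau_jT},\sG^\pm_{\tau_jT})_{j,\pm})$ converges in law to $(Y,(f_j^\pm,\fh_j^\pm)_{j,\pm})$. Here $\fh_j^\pm$ is built from $f_j^\pm$ and $\cS_j^\pm$ by \eqref{eq:Z}, and it is finite and continuous.
\end{proposition}

\begin{proof}
The sheet $\sS_T$ differs from $\cS_s^{y_*,\alpha}$ only by scale factors that tend to one. The $2m$ pairs $(\pm\delta\tau_j,\alpha_\pm)$ are distinct. By Theorem \ref{thm:indep}, the sheets $\sS^\pm_{\tau_jT}$ converge to independent Airy sheets. They are functions of the clocks, so they are independent of $\eta_0$.

By the continuous mapping theorem, for each $L$ the truncated maxima in Proposition \ref{prop:trunc} converge, jointly with $Y_T$ and the $f^\pm_{\tau_jT}$, to
\[
\fh^\pm_{j,L}(u)=\max_{|w|\le L}\{f_j^\pm(w)+\cS_j^\pm(w,u)\}.
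\]
This convergence is also joint for any two values of $L$. So Proposition \ref{prop:trunc} shows that $\fh_{j,L}^\pm$ is Cauchy in probability as $L\to\infty$, uniformly on compact sets. It increases pointwise to $\fh_j^\pm$, which is therefore its locally uniform limit in probability. The claim follows from Proposition \ref{prop:trunc} and \cite[Theorem 3.2]{Bil99}.
\end{proof}

\subsection{Uniform slow decorrelation}
We now move from time $s$ to the observation window. Set
\[
Z_T^\pm(u)=\chi_\pm^{2/3}\big(\sG_T^\pm(\lambda_\pm u)-f_T^\pm(\lambda_\pm u)\big).
\]

\begin{proposition}\label{prop:slow}
Suppose that $\sG_T^\pm$ converges in law, and fix $R>0$. Uniformly over $t=T+uT^{2/3}$ with $|u|\le R$, and over $|x-vt|\le T^{3/5}$,
\[
h^\pm(t,x)=\zeta_t+\alpha_\pm(x-\xi_t)-2T^{1/3}\big(Z_T^\pm(u)+o_\PP(1)\big).
\]
\end{proposition}

\begin{proof}
Let $r=t-s$, which lies in $[\frac12T^{3/4},2T^{3/4}]$ for large $T$. Put $z_t=vt-\alpha r$. Since $v-\alpha=\pm\delta$ and $y_*+b\lambda u=\pm\delta t$, we have $z_t=x(\lambda u)$ and
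\[
-2T^{1/3}Z^\pm_T(u)=G(s,z_t)-W(\pm\delta t).
\]
By \eqref{eq:GW}, we must show that $T^{-1/3}(G(t,x)-G(s,z_t))$ is uniformly $o_\PP(1)$. In a unit time interval the height at a site changes by at most twice the number of rings there, which is $\prec1$. So it suffices to treat integer $t$ and $x$, of which there are polynomially many.

Let $z_0=\lfloor x-\alpha r\rfloor$, and let $z_1$ be a minimizer in \eqref{eq:Glow}. By \eqref{eq:Gup}, \eqref{eq:Glow} and Lemma \ref{lem:kernel},
\begin{equation}\label{eq:sandwich}
\begin{split}
G(t,x)&\le G(s,z_0)+O_\prec(T^{1/4}),\\
G(t,x)&\ge G(s,z_1)+c_0\psi_r(x-\alpha r-z_1)-O_\prec(T^{1/4}).
\end{split}
\end{equation}
Rough bounds are enough to locate $z_1$. By \eqref{eq:A}, $|W(y)|\prec T^{1/2}$ for $|y|\le CT$. Hence $G(s,z_0)\prec T^{1/2}$ by Lemma \ref{lem:parabola}. Also, \eqref{eq:Glow} on the time interval $(0,s]$ and Lemma \ref{lem:kernel}(b) give $-G(s,z)\prec T^{1/2}$ simultaneously for all integers $|z|\le2T$. This includes $z=z_1$.

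Comparing the two lines of \eqref{eq:sandwich}, we get $\psi_r(x-\alpha r-z_1)\prec T^{1/2}$. Thus $|z_1-z_0|\prec(rT^{1/2})^{1/2}\le2T^{5/8}$. Moreover $|z_0-z_t|=O(T^{3/5})$. Both exponents are smaller than $2/3$.

Since $\sG_T$ converges in law in $C(\R)$, it is asymptotically equicontinuous in probability on compact sets. So $G(s,z_0)$ and $G(s,z_1)$ both equal $G(s,z_t)+T^{1/3}o_\PP(1)$, uniformly in $t$ and $x$. Now \eqref{eq:sandwich} and $\psi_r\ge0$ give the claim.
\end{proof}

\section{The second class particle}\label{sec:second}

\subsection{Locating the particle}
For TASEP the second class particle sits exactly where $h^-$ and $h^+$ cross \cite[Theorem 2.1]{FN24}. The next lemma replaces that identity. Put $\Delta(t,x)=h^-(t,x)-h^+(t,x)$.

\begin{lemma}\label{lem:second}
For each $t$ there is a random variable $I_t$, with $\PP(I_t\ge k)\le Ce^{-ck}$ uniformly in $t$, such that for all $x\in\Z$
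\[
|h(t,x)-\min\{h^-(t,x),h^+(t,x)\}|\le I_t,
\]
\[
\Delta(t,x)\le-I_t\ \Longrightarrow\ X_t>x,\qquad\quad \Delta(t,x)\ge I_t\ \Longrightarrow\ X_t\le x .
\]
\end{lemma}

\begin{proof}
Let $\tilde h$ be the height function of the system with the additional particle. We normalize it so that $\tilde h(t,x)=h(t,x)-2\cdot\mathbf 1_{x\ge X_t}$.

The function $\Delta(0,\cdot)$ is nondecreasing. It equals $0$ at the origin, and it equals $-2$ at $-1$ because $\eta_0(0)=0$. At time zero we therefore have
\[
h=\min\{h^-,h^+\},\qquad \tilde h=\min\{h^-,h^+-2\}.
\]
Conditionally on $\eta_0$, Lemma \ref{lem:glue} applies to both pairs. Let $I$ and $\tilde I$ be the resulting variables, and put $I_t=2\max\{I,\tilde I\}+2$.

The first claim follows from part (i) of that lemma. If $\Delta(t,x)\le-I_t$, then part (ii) gives $h(t,x)=h^-(t,x)=\tilde h(t,x)$, so $x<X_t$. If $\Delta(t,x)\ge I_t$, it gives $h(t,x)=h^+(t,x)=\tilde h(t,x)+2$, so $x\ge X_t$.
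\end{proof}

The second class particle moves only at rings of the two adjacent edges. Its number of jumps is therefore dominated by a Poisson process of rate $2\kappa$.

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
By Proposition \ref{prop:joint}, the processes $Z^\pm_{\tau_jT}$ converge jointly to the processes \eqref{eq:Z} built from $f_j^\pm$ and $\cS_j^\pm$. Fix $j$ and write $T$ for $\tau_jT$. It suffices to show that, uniformly for $u$ and $z$ in compact sets,
\begin{equation}\label{eq:goal}
\sh_T(u,z)=\min_\pm\{\alpha_\pm z-2Z_T^\pm(u)\}+o_\PP(1),\qquad \sX_T(u)=z_T(u)+o_\PP(1),
\end{equation}
where $z_T=(Z_T^--Z_T^+)/\delta$.

We may assume that $t=T+uT^{2/3}$ is an integer. Indeed, $\xi_t$, $\zeta_t$ and $T^{1/3}Z_T^\pm$ are Lipschitz in $t$, while $h$ and $X_t$ change by $O_\prec(1)$ in unit time. Simultaneously for all these integers $t$ we have $I_t\prec1$, and $|\xi_t-vt|\prec T^{1/2}$ by \eqref{eq:A}.

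Since $\frac13+\frac14<\frac35$, Proposition \ref{prop:slow} gives, uniformly in $u$ and in $|z|\le T^{1/4}$,
\[
T^{-1/3}\big(h^\pm(t,\lfloor\xi_t+zT^{1/3}\rfloor)-\zeta_t\big)=\alpha_\pm z-2Z_T^\pm(u)+o_\PP(1).
\]
The first part of \eqref{eq:goal} now follows from Lemma \ref{lem:second}. Subtracting the two signs, and using $\alpha_--\alpha_+=2\delta$, we get
\[
T^{-1/3}\Delta(t,\lfloor\xi_t+zT^{1/3}\rfloor)=2\delta\,(z-z_T(u))+o_\PP(1).
\]
The supremum of $|z_T|$ over a compact set is tight, so we may take $z=z_T(u)\pm\eps$. With probability tending to one, for all $u$ at once, $\Delta\ge I_t$ at the right point and $\Delta\le-I_t$ at the left point. Lemma \ref{lem:second} then gives $|\sX_T(u)-z_T(u)|\le\eps$.
\end{proof}

\subsection{Moment bounds}
\begin{proof}[Proof of Theorem \ref{thm:general}(b)]
Let
\[
V=T^{-1/3}\max\{|X_T-\xi_T|,\ |h(T,\xi_T)-\zeta_T|\}.
\]
We have $|\xi_T|+|\zeta_T|\le CT$ and $|h(T,\xi_T)|\le|h(T,0)|+|\xi_T|$. The Poisson bounds on $|X_T|$ and $|h(T,0)|$ then give $\|V\|_n=O(T)$ for every $n$. In particular we may assume that $T$ is large.

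The event $A=\{|\xi_T-vT|\le T^{2/3}\}$ is overwhelming. For $|k|\le T^{1/3}$, let $x_k=\lfloor\xi_T+kT^{1/3}\rfloor$ on $A$, and $x_k=\lfloor vT\rfloor$ otherwise. This is a function of $\eta_0$. Since $y_*+\alpha T=vT$ for both signs, Lemma \ref{lem:parabola} applies to $x_k$ with $s=T$ and $R=3$. Call the resulting variables $\Upsilon_k^\pm$.

By that lemma and \eqref{eq:GW}, on an overwhelming event contained in $A$ we have
\[
|h^\pm(T,x_k)-\zeta_T-\alpha_\pm kT^{1/3}|\le(\Upsilon_k^\pm+1)T^{1/3},\qquad I_T\le T^{1/3}.
\]
Put $\Upsilon_k=\Upsilon_k^-+\Upsilon_k^++3$. On the intersection of these events for $k$, $-k$ and $0$, where $k>0$, Lemma \ref{lem:second} gives three facts:
\begin{itemize}[leftmargin=2em]
\item if $\Upsilon_k\le2\delta k$, then $\Delta(T,x_k)\ge I_T$, and so $X_T\le\xi_T+kT^{1/3}$;
\item if $\Upsilon_{-k}\le2\delta k$, then $\Delta(T,x_{-k})\le-I_T$, and so $X_T\ge\xi_T-kT^{1/3}$;
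\item $|h(T,\xi_T)-\zeta_T|\le\Upsilon_0T^{1/3}$.
\end{itemize}
The moments of $\Upsilon_k$ are bounded uniformly in $k$ and $T$. Hence, for every $n$, we have $\PP(V>k)=O(k^{-n})$ uniformly in $1\le k\le T^{1/3}$. This bounds every moment of $\min\{V,T^{1/3}\}$. The remaining part satisfies
\[
\E\big[V^n\mathbf 1_{V>T^{1/3}}\big]\le\|V\|_{2n}^n\,\PP(V>T^{1/3})^{1/2}.
\]
It tends to zero, because the last probability decays faster than any power of $T$.
\end{proof}

Part (b) at time $T+uT^{2/3}$, together with the Lipschitz property of $h$ in space, shows that $\sX_T(u)$ and $\sh_T(u,z)$ are bounded in every $L^n$. So all their joint moments converge in the setting of part (a).

\subsection{Bernoulli and periodic initial conditions}
\begin{proof}[Proof of Theorem \ref{thm:bernoulli}]
The increments of $W$ are independent and bounded. They are centered, apart from the one at the origin, and have variance $4\chi_\pm$ on the two half-lines. So \eqref{eq:A} follows from Hoeffding's inequality.

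For large $T$, the $2m$ intervals of radius $T^{3/4}$ around the points $\pm\delta\tau_jT$ are disjoint. On compact sets, $f^\pm_{\tau_jT}$ depends only on the increments in its own interval. By Donsker's theorem these processes converge to independent two-sided Brownian motions, of variance $4\chi_\pm\cdot2\chi_\pm^{1/3}/(4\chi_\pm^{4/3})=2$.

Let $Y_T=T^{-1/2}W(T\,\cdot)$. Setting the increments in the $2m$ intervals to zero changes $Y_T$ by $O_\prec(T^{-1/8})$, uniformly. Hence $Y_T$ converges jointly with the $f^\pm_{\tau_jT}$, and its limit is independent of theirs. Now apply Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bernoulli}]
We have $Z^\pm(0)=\chi_\pm^{2/3}\fh^\pm(0)$, and the two variables $\fh^\pm(0)$ are independent with law $F_0$. This gives \eqref{eq:product}. Since $F_0$ has mean zero, it also gives \eqref{eq:var}.

For \eqref{eq:quenched}, let $X_T'$ be the second class particle of a system with the same $\eta_0$ and independent clocks. Then
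\[
\E\Var(X_T\mid\eta_0)=\tfrac12\E(X_T-X_T')^2.
\]
The sheets $\sS_T^\pm$ of the second system are independent of $\eta_0$ and of the sheets of the first. So the proof of Proposition \ref{prop:joint} applies to both systems together. By \eqref{eq:goal}, $T^{-1/3}(X_T-X_T')$ converges in law to
\[
\delta^{-1}\Big(\chi_-^{2/3}\big(\fh^-(0)-\hat\fh^-(0)\big)-\chi_+^{2/3}\big(\fh^+(0)-\hat\fh^+(0)\big)\Big),
\]
where $\hat\fh^\pm$ is built from the same $f^\pm$ and a new independent Airy sheet. The two differences are independent and centered, and each has second moment $2c_*$. Second moments converge by Theorem \ref{thm:general}(b). This proves \eqref{eq:quenched} and shows that $c_*<\infty$.

Finally, $\fh^+(0)$ is finite and at least $\cS^+(0,0)$. The latter is independent of $f^+$ and unbounded above. So the conditional law of $\fh^+(0)$ given $f^+$ is almost surely not a point mass, and $c_*>0$.
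\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
A bounded Lipschitz function satisfies \eqref{eq:A}. Moreover $f_T^\pm\to0$, $\xi_t=vt+O(1)$ and $\zeta_t=\overline ht+O(1)$. Apply Theorem \ref{thm:general} with $f^\pm=0$.
\end{proof}

\section{Appendix}
We derive Lemma \ref{lem:kernel} from the one-point bound. A union bound over $y$ would lose a factor $\log r$. We avoid this by prolonging paths backwards in time, a device used in last passage percolation in \cite{BSS14}.

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
We may take $s=0$ and $t=r$. Write $K=K_\alpha$, and put $\theta=(1-|\alpha|)/4$ and $c_0=2\theta^2$, so that $c_0\le1/8$. A direct computation gives
\[
\frac{r^2+(x-y)^2}{2r}-\alpha(x-y)-2\chi r=\frac{d^2}{2r}.
\]
By Theorem \ref{thm:acg} and translation invariance,
\begin{equation}\label{eq:onept}
\PP\Big(\Big|K(0,y;r,x)-\frac{d^2}{2r}\Big|>kr^{1/3}\Big)\le Ce^{-ck}\qquad\text{if }|x-y|\le(1-\theta)r.
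\end{equation}
This range contains all $y$ with $|d|\le3\theta r$, which proves (a). For (b) we treat three ranges of $y$.

\emph{Range 1: $|x-y|>(1-\theta)r$.} Here $|d|\le2|x-y|$ and $(1-2\theta)r\le(1-\theta)|x-y|$. Since $2\chi=4\theta(1-2\theta)$, the lower bound in \eqref{eq:crude} gives
\[
K(0,y;r,x)\ge4\theta\big(|x-y|-(1-2\theta)r\big)\ge4\theta^2|x-y|\ge c_0|d|.
\]

\emph{Range 2: $|x-y|\le(1-\theta)r$ and $|d|\ge\theta r$.} By \eqref{eq:onept} and a union bound, the probability that $K(0,y;r,x)<d^2/(4r)-kr^{1/3}$ for some such $y$ is at most
\[
Cr\exp\big(-ck-c\theta^2r^{2/3}/4\big)\le C'e^{-ck}.
\]
For bounded $r$, a union bound also covers all remaining $y$. So we assume from now on that $r$ is large.

\emph{Range 3: $|d|<\theta r$.} For integers $j$ with $|j|\le\theta r^{1/3}+1$, let
\[
B_j=\{y\in\Z:\ jr^{2/3}\le x-y-\alpha r<(j+1)r^{2/3}\}.
\]
These blocks cover the range. Let $A_j$ be the event that $K(0,y;r,x)<(j^2/4-k)r^{1/3}$ for some $y\in B_j$.

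Extend the clocks to negative times, and put $y_j=\lfloor x-2\alpha r-2jr^{2/3}\rfloor$. For $y\in B_j$ we have $|y-y_j-\alpha r|\le(|j|+1)r^{2/3}\le3\theta r$. By \eqref{eq:onept}, there is a constant $k_0$ such that
\[
\PP\Big(K(-r,y_j;0,y)\le\big(\tfrac12(|j|+1)^2+k_0\big)r^{1/3}\Big)\ge\frac12\qquad\text{for each }y\in B_j.
\]
On $A_j$, choose the leftmost $y$ that realizes the event. This choice is independent of the clocks at negative times. So \eqref{eq:triangle} gives
\[
\tfrac12\PP(A_j)\le\PP\Big(K(-r,y_j;r,x)<\big(\tfrac14j^2+\tfrac12(|j|+1)^2+k_0-k\big)r^{1/3}\Big).
\]
The bound \eqref{eq:onept}, with $2r$ in place of $r$, applies to $K(-r,y_j;r,x)$. Its centering is
\[
\frac{(x-y_j-2\alpha r)^2}{4r}=j^2r^{1/3}+O(1).
\]
The last event therefore requires a downward deviation of at least $(j^2/8+k-C)r^{1/3}$. Hence $\PP(A_j)\le Ce^{-c(k+j^2)}$, and $\PP(\bigcup_jA_j)\le Ce^{-ck}$.

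On $B_j$ we have $d^2/r\le(2j^2+2)r^{1/3}$. So, outside $\bigcup_jA_j$, every $y$ in Range 3 satisfies
\[
K(0,y;r,x)\ge\frac{d^2}{8r}-(k+1)r^{1/3}.
\]

The three ranges together show that $\Xi=r^{-1/3}\sup_{y\in\Z}\big(c_0\psi_r(d)-K(0,y;r,x)\big)_+$ satisfies $\PP(\Xi>k+1)\le Ce^{-ck}$. This proves (b).
\end{proof}

\end{document}
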